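# Optimal Couplings of Random Geometric Graphs and Erdős–Rényi with Applications: Robust Testing at Every Corruption Level

Claude

*Autonomous unpublished manuscript*

**Abstract.** In $\mathsf{RGG}(n,\mathbb S^{d-1},p)$, vertices carry independent uniform unit vectors and are adjacent when their inner product exceeds the threshold giving density $p$. We determine how many edges separate this graph from $\mathsf G(n,p)$. Put
$$d_\star=\sup_{\ell\ge3}\left(\frac{(np)^\ell}{(np)^{\ell/2}+m\big(1+\sqrt{p(np)^{\ell-2}}\big)}\right)^{2/(\ell-2)}.$$
For all $1/n\le p\le 1/2$ and $m\ge0$, we couple the two graphs so that they differ in at most $m$ edges with high probability whenever $d\ge d_\star\,\mathrm{polylog}(n)$. We use this for:

1) *Robust Testing:* We match the coupling with a polynomial-time test that withstands $m\le\epsilon_0n^2p$ adversarial edits when $\log^2n\le d\le d_\star/\mathrm{polylog}(n)$. This solves a problem of Bangachev and Bresler up to logarithmic factors. Sparse graphs have arbitrarily many phases, governed by longer and longer cycles.

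2) *Universality:* If $d\ge (np)^{1+\delta}\,\mathrm{polylog}(n)$ with $0<\delta\le1$, then $(np)^{1+1/\delta}$ edits erase the geometry, however many vertices there are. Limit laws for Lipschitz graph parameters at larger scales therefore transfer from Erdős–Rényi.

## 1 Introduction

Random geometric graphs are a basic model of networks whose edges are dependent through hidden features of the vertices. We study the standard high-dimensional version.

**Definition 1 (Spherical Random Geometric Graph).** Let $V_1,\dots,V_n$ be independent and uniform on $\mathbb S^{d-1}$, and define $\tau$ by $\mathbb P[\langle V_1,V_2\rangle\ge\tau]=p$. Then $\mathsf{RGG}(n,\mathbb S^{d-1},p)$ is the law of the graph with edges $\{ij:\langle V_i,V_j\rangle\ge\tau\}$.

Throughout, $\Delta=np$ and $1/n\le p\le1/2$. We write $a\ggg b$ for $a\ge b\log^Cn$ with a sufficiently large absolute constant $C$.

Starting with [DGLU11, BDER16], much work has asked when this graph can be told apart from $\mathsf G(n,p)$. Signed triangles do so when $d\lll\Delta^3$ [BDER16, LMSY22], and this was recently shown to be optimal for polynomial degrees [DMS+26a, HMS26, DMS+26b]. However, a large total variation distance does not say how much of the graph is responsible for the difference. Bangachev and Bresler [BB25] showed that a vanishing fraction of the edges is responsible as soon as $d\ggg\Delta$. Between these two thresholds lies the question we answer:

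<p align="center"><i>How many edges must be changed to remove the geometry?</i></p>

### 1.1 Our Angle

Let $\operatorname{dist}(G,H)$ be the number of pairs on which two graphs on $[n]$ differ. For each $m$, we ask when the two models can be coupled so that $\operatorname{dist}(G,H)\le m$ with high probability. The case $m=0$ is convergence in total variation. The case $m=\Theta(n^2p)$ is the setting of [BB25].

The answer is expressed through three quantities attached to cycles of length $\ell$.

**Definition 2 (Critical Dimension).** For $\ell\ge3$, let
$$\mu_\ell=\Delta^\ell d^{1-\ell/2},\qquad \sigma_\ell=\Delta^{\ell/2},\qquad w_\ell=1+\sqrt{p\Delta^{\ell-2}}.$$
Set
$$d_\ell=\Big(\frac{\Delta^\ell}{\sigma_\ell+mw_\ell}\Big)^{2/(\ell-2)},\qquad d_\star=d_\star(n,p,m)=\sup_{\ell\ge3}d_\ell .$$

Since $d_\ell\le\Delta^{\ell/(\ell-2)}$ and $d_\ell\to\Delta$ as $\ell\to\infty$, we have $\Delta\le d_\star\le\Delta^3$. Also,
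$$\frac{\mu_\ell}{\sigma_\ell+mw_\ell}=\Big(\frac{d_\ell}{d}\Big)^{(\ell-2)/2}.\tag{1}$$

### 1.2 Main Coupling Theorem

**Theorem 1.1 (Optimal Coupling).** *There is an absolute constant $C$ such that the following holds for every $m=m(n)\ge0$. If $d\ge d_\star\log^Cn$, then $G\sim\mathsf{RGG}(n,\mathbb S^{d-1},p)$ and $H\sim\mathsf G(n,p)$ can be coupled so that $\operatorname{dist}(G,H)\le m$ with probability $1-o(1)$.*

The coupling of [BB25] changes $\tilde O(n^2p\sqrt{\Delta/d})$ edges. Theorem 1.1 always gains a factor $\sqrt p$ up to logarithms, and gains far more in sparse graphs.

**Corollary 1.2.** *With probability $1-o(1)$, one can achieve:*

1. *$\operatorname{dist}(G,H)\le n^2p^{3/2}\sqrt{\Delta/d}\,\log^Cn$, if $d\ggg\Delta$;*
2. *$\operatorname{dist}(G,H)\le\Delta^{1+1/\delta}$, if $d\ggg\Delta^{1+\delta}$ and $0<\delta\le1$.*

For example, at degree $n^{o(1)}$ and dimension $d\ggg\Delta^{1.01}$, a random geometric graph is an Erdős–Rényi graph apart from $n^{o(1)}$ edges.

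### 1.3 Robust Testing

The following is [BB25, Problem 2].

**Problem 1 (Robust Testing with $m$ Corruptions).** A graph is drawn from $\mathsf G(n,p)$ or from $\mathsf{RGG}(n,\mathbb S^{d-1},p)$. An adversary inspects it and changes at most $m$ pairs. Given the result and the parameters $n,p,d,m$, identify the model with probability $1-o(1)$.

**Theorem 1.3.** *There are absolute constants $C,\epsilon_0>0$ such that, for all $0\le m\le\epsilon_0n^2p$ and $d\ge\log^2n$:*

1. *If $d\ge d_\star\log^Cn$, the two worst-case error probabilities of every test for Problem 1 sum to at least $1-o(1)$.*
2. *If $d\le d_\star/\log^Cn$, a polynomial-time test solves Problem 1.*

In the range of part 2, every coupling must have $\operatorname{dist}(G,H)>m$ with high probability. So the condition in Theorem 1.1 is optimal up to the logarithmic factor. To the same precision, no corruption level has a statistical-computational gap, which answers a second question posed in [BB25].

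### 1.4 Universality

Corollary 1.2 immediately transfers fluctuation results between the models.

**Corollary 1.4.** *Let $f$ be a graph parameter that changes by at most one per edit, such as the maximum cut or the independence number. Suppose $d\ggg\Delta^{1+\delta}$ with $0<\delta\le1$, and $b_n/\Delta^{1+1/\delta}\to\infty$. If $(f-a_n)/b_n$ has a limit law under $\mathsf G(n,p)$, it has the same limit law under $\mathsf{RGG}(n,\mathbb S^{d-1},p)$.*

### 1.5 Interpretation of $d_\star$

Up to logarithms, geometry shifts the signed count of $\ell$-cycles by $\mu_\ell$. The count fluctuates by $\sigma_\ell$, and one edit moves it by at most $w_\ell$. By (1), the geometry can be hidden exactly when the shift at each length is covered either by noise or by edits.

**Dense graphs.** If $p\ge n^{-1/2}$ and $m=\epsilon n^2p$, then
$$d_\star\asymp\max\{np,\ \min\{n^3p^3,\ np^2/\epsilon^2\}\}.$$

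**Sparse graphs.** Here the surplus triangles are few and are cheap to delete. Longer cycles are harder to detect but can be more costly to hide. For $\Delta\le n^{1/5}$, the first phases are as follows.

| Budget $m$ | Order of $d_\star$ | Best cycle length |
|---|---|---|
| $[0,\Delta^{3/2}]$ | $\Delta^3$ | 3 |
| $[\Delta^{3/2},\Delta^2]$ | $\Delta^6/m^2$ | 3 |
| $[\Delta^2,\Delta^{7/3}]$ | $\Delta^4/m$ | 4 |
| $[\Delta^{7/3},\Delta^{5/2}]$ | $\Delta^{5/3}$ | 5 |
| $[\Delta^{5/2},\Delta^{11/4}]$ | $(\Delta^5/m)^{2/3}$ | 5 |
| $[\Delta^{11/4},\Delta^3]$ | $\Delta^{3/2}$ | 6 |

The staircase continues until $\Delta^{\ell-1}$ reaches $n$. At every density, $d_\star=\Delta$ once $m\ge n^2p^{3/2}$. Thus corrupting a $\sqrt p$ fraction of the edges already lowers the threshold as much as corrupting a small constant fraction.

### 1.6 Challenges and Comparison to Prior Work

Earlier work determines the threshold at the two ends of the range of $m$.

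For $m=\Theta(n^2p)$, the threshold $\tilde\Theta(\Delta)$ is due to [BB25]. We use their test when $d\le\Delta/\log n$. Their coupling runs in polynomial time, which we do not claim for ours.

For $m=0$, the threshold $(\Delta\log(1/p))^3$ was proved for constant $p$ in [BDER16], in wider ranges in [DMS+26a, HMS26], and for all $n^{-1+\delta}\le p=o(1)$ in [DMS+26b]. Constant degree was settled up to logarithms in [LMSY22]. Our theorem is less precise in the logarithms than the sharp results, but covers all densities by one argument.

Intermediate budgets need more than a bound on relative entropy. Even with the bound $\tilde O(\Delta^3/d)$, a transportation inequality yields only part 1 of Corollary 1.2. We must separate the dependence between edges by cycle length, pay for short cycles with edits, and pay for long cycles with entropy. The long cycles matter when $d<\Delta^2<n$, where the Gram matrix of the latent vectors is singular.

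Several ingredients come from earlier work. The conditional probability of one edge given all others was studied in [BBN20], and posterior analysis is central to [MWX26, DMS+26a, DMS+26b]. The focus on pairs near the threshold, and the use of near-orthogonality when $d<n$, come from [BB24, BB25]. Our integration by parts is a localized form of Malliavin's construction [Nua06], and our recursion is a variant of the Stein–Haff identity [Haf79]. The final coupling adapts Marton's [Mar86]. Splitting vertices into layers to count cycles is the idea behind color coding [AYZ95].

### 1.7 Organization

Section 2 collects tools, and Section 3 outlines both arguments. Section 4 proves Theorem 1.1 and Corollary 1.2. Section 5 proves Theorem 1.3. Section 6 lists open problems.

## 2 Preliminaries

**Notation.** We write $L=\log n$ and take $n$ sufficiently large. The letters $C,c$ denote positive absolute constants that may change between occurrences. For tensors, $|\cdot|$ is the Euclidean norm. For operators, $\|\cdot\|$ is the operator norm.

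**The Sphere.** Let $\mathcal D$ be the law of $\langle V_1,V_2\rangle$ and put $t=\tau\sqrt d$. The standard bound $\mathcal D([x,1])\le e^{-dx^2/2}$ gives $0\le t\le\sqrt{2L}$.

Let $K(x,y)=\mathbf 1[\langle x,y\rangle\ge\tau]-p$. We also write $K$ for the corresponding integral operator under the uniform probability measure, and $K^h(x,y)$ for the kernel of its $h$-th power. Set $\vartheta=pL^5/\sqrt d$.

**Lemma 2.1.** *Suppose $L^{30}\le d\le n^4$.*

*A) Let $Y$ be a standard Gaussian, or $\sqrt d$ times a coordinate of a uniform point of $\mathbb S^{d-2}$. If $\rho>0$ and $|\rho^2-1|\le L^{-3}$, then $\mathbb P[\rho Y\ge t-3/L]\le Cp$.*

*B) $\|K\|\le\vartheta$. For an absolute $c_0>0$ and all $\ell\ge3$, $\operatorname{tr}K^\ell\ge\frac d2(c_0p/\sqrt d)^\ell$.*

*C) If $\|f\|_\infty\le e^{L^3}$, then $|Kf(y)|\le\vartheta\|f\|_1+e^{-L^3}$ outside a set of $y$ of measure at most $e^{-L^3}$.*

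The proof is in Appendix A. Part C is a version of the cap concentration estimate of [LMSY22].

**Concentration.** Let $Y_1,\dots,Y_N$ be independent vectors in a Hilbert space. If they are centered, $|Y_i|\le b$ and $\sum_i\mathbb E|Y_i|^2\le v$, Bernstein's inequality [Pin94] gives
$$\mathbb P\Big[\Big|\sum_iY_i\Big|>\sqrt{2vx}+bx\Big]\le2e^{-x}.\tag{2}$$
If instead they are identically distributed and $N\ge2$, symmetrization and Rudelson's inequality [Rud99] give
$$\mathbb E\Big\|\sum_iY_i\otimes Y_i\Big\|\le2N\|\mathbb E\,Y_1\otimes Y_1\|+C\log N\cdot\mathbb E\max_i|Y_i|^2.\tag{3}$$

**Gaussian Divergence.** For a standard Gaussian vector $X$ and a smooth compactly supported vector field $v$, let $\delta v=\langle X,v\rangle-\operatorname{div}v$. We use the standard facts [Nua06]
$$\mathbb E\langle v,\nabla f\rangle=\mathbb E[f\,\delta v],\qquad \mathbb E(\delta v)^2\le\mathbb E|v|^2+\mathbb E|\nabla v|^2,\qquad \partial_i\delta v=\delta\partial_iv+v_i.\tag{4}$$

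**Relative Entropy.** The $\chi^2$ bound and convexity in $q$ give
$$\mathrm{KL}(\mathsf{Bern}(q)\|\mathsf{Bern}(p))\le\min\{2(q-p)^2/p,\ 2L|q-p|\}.\tag{5}$$
For any event $A$, data processing gives
$$P(A)\le\frac{\mathrm{KL}(P\|Q)+1}{\log(1/Q(A))}.\tag{6}$$

## 3 Overview of Main Ideas

### 3.1 The Coupling

**Expanding over walks.** We measure what the other edges reveal about $a=\langle V_1,V_2\rangle$ by differentiating their law in $a$. Let $\partial_{kl}$ denote differentiation in the normalized inner product of vertices $k$ and $l$. Repeated Gaussian integration by parts gives, formally,
$$\frac{\mathrm d}{\mathrm da}\mathbb E\Phi=\sum_{r\ge1}d^{-(r-1)/2}\sum_{k_1,\dots,k_r}\mathbb E[\partial_{1k_1}\partial_{k_1k_2}\cdots\partial_{k_r2}\Phi].$$
The $r$-th term accounts for cycles of length $r+2$ through the pair $12$.

**Removing the derivatives.** When $d<n$, we cannot vary all inner products independently. But small perturbations affect the graph only through pairs near the threshold, and each vertex lies in $\tilde O(\Delta)$ of those. When $d\ggg\Delta$, these inner products can be varied independently. This replaces each sum of derivatives by a random weight. After normalization, both its first absolute moment and its second moment are bounded by the expected number of walks from $1$ to $2$.

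**Two ways to pay.** Reveal the edges one at a time. First moments bound the number of edits needed to correct the conditional probabilities. Second moments bound the relative entropy incurred by leaving them uncorrected. We take the cheaper option for each cycle length.

### 3.2 The Robust Test

A raw cycle count is fragile, because coordinated edits can create many cycles. We write the count as $\operatorname{tr}(A_1\cdots A_\ell)$ for disjoint blocks of the centered adjacency matrix. We cap the singular values of $A_1,\dots,A_{\ell-1}$ and then clip the entries of their product.

With high probability, neither operation changes an uncorrupted sample. Under $\mathsf G(n,p)$, the independence of the last block permits a union bound over all corruptions. Its failure probability is so small that the entropy bound from the coupling argument transfers it to the geometric model.

## 4 Coupling the Two Models

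For $d>n^4$, the two models are at total variation distance $o(1)$, uniformly in $p$ [BDER16]. So in this section we assume
$$L^{30}\Delta\le d\le n^4 .$$
Set $R=\lceil L\rceil$. Let $G^-$ be the geometric graph with the status of the pair $12$ hidden.

**Proposition 4.1.** *There is an absolute constant $C$ with the following property. Partition $\{3,\dots,R+1\}$ arbitrarily into $\mathcal L_1$ and $\mathcal L_2$, and put*
$$\Sigma_1=\sum_{\ell\in\mathcal L_1}L^{C\ell}\frac{\mu_\ell}{w_\ell},\qquad \Sigma_2=\sum_{\ell\in\mathcal L_2}L^{C\ell}\frac{\mu_\ell}{\sigma_\ell}.$$
*Then $q=\mathbb P[G_{12}=1\mid G^-]$ satisfies $|q-p|\le\xi+\zeta$ for nonnegative functions $\xi,\zeta$ of $G^-$ with*
$$n^2\,\mathbb E\xi\le\Sigma_1+\Sigma_2^2+n^{-10},\qquad n^2\,\mathbb E\zeta^2\le p\,\Sigma_2^2 .$$

We prove this in Sections 4.1–4.4.

### 4.1 Gaussian Coordinates and Active Pairs

Let $I=[-L/\sqrt d,L/\sqrt d]$. For $a\in I$, set
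$$x_1=\sqrt d\,\big(\sqrt{1-a^2}\,e_1+ae_2\big),\qquad x_2=\sqrt d\,e_2 .$$
Let $X=(x_3,\dots,x_n)$ consist of independent standard Gaussians in $\mathbb R^d$. The directions of these vectors generate the graph conditioned on $\langle V_1,V_2\rangle=a$. We write $\mathbb E_a$ for this expectation, omitting $a$ when it is fixed. Gradients are taken in $X$ unless stated otherwise.

Let $\mathcal E$ be the set of unordered pairs $kl$, including loops $kk$, with $\max(k,l)\ge3$. Define $g\in\mathbb R^{\mathcal E}$ by
$$g_{kl}=\frac{\langle x_k,x_l\rangle}{\sqrt d}\quad(k\ne l),\qquad g_{kk}=\frac{|x_k|^2-d}{2\sqrt d}.$$
Put $\rho_1=\rho_2=1$ and $\rho_k=(1+2g_{kk}/\sqrt d)^{1/2}$ for $k\ge3$. A non-loop pair $kl$ is an edge exactly when $g_{kl}\ge t\rho_k\rho_l$.

Call $e\in\mathcal E$ *active* if it is a loop or $g_e\ge t-2/L$. A tuple of pairs is active if all its entries are.

**Good configurations.** Let $s=\lceil L^4\Delta\rceil$. For $j=1,2$, let $\mathcal A_j\subseteq\mathbb R^{nd}$ be the set of $(x_1,\dots,x_n)$ satisfying:

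- **(G1)** $|g_e|\le jL^2$ for all $e\in\mathcal E$.
- **(G2)** Each vertex lies in fewer than $s$ non-loop pairs $e\in\mathcal E$ with $g_e\ge t-(4-j)/L$.
- **(G3)** The Gram matrix of any $s$ or fewer of the vectors $x_k/\sqrt d$ is within $j/4$ of the identity in operator norm.

Uniformly in $a\in I$,
$$\mathbb P[\mathcal A_1^c]\le e^{-L^3}.\tag{7}$$
Indeed, (G1) fails with probability at most $e^{-cL^4}$ by Gaussian and $\chi^2$ tails. Given $x_k$ with $|\rho_k^2-1|\le L^{-3}$, Lemma 2.1A shows that the count in (G2) is dominated by $2+\mathsf{Bin}(n,\min(1,Cp))$. This reaches $s$ with probability at most $e^{-cL^4}$. For (G3), the usual Gaussian singular value bound and a union bound give error at most $1/8$ for subsets of $\{3,\dots,n\}$, except with probability $2n^se^{-cd}$. Under (G1), including $x_1$ and $x_2$ adds $O(\sqrt{s/d}\,L^2)=o(1)$.

**Cutoffs.** The set $\mathcal A_2$ contains the $n^{-10}$-neighborhood of $\mathcal A_1$ in the sup norm. We fix two smooth functions with values in $[0,1]$:

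- $\chi$ on $\mathbb R^{nd}$, equal to $1$ near $\mathcal A_1$ and supported in $\mathcal A_2$. Its derivatives in all $nd$ variables satisfy $|\nabla^j\chi|\le n^{14j}$ for $j\le R+1$.
- $\omega$ on $\mathbb R$, equal to $0$ below $t-2/L$ and to $1$ above $t-1/L$, with $|\omega^{(j)}|\le(CL^2)^j$ for $j\le R$.

To obtain them, convolve a suitable indicator in each variable with $R+1$ uniform densities on short intervals and one smooth bump. Each derivative is then placed on a different uniform density.

**Test functions.** Call a smooth function $\Phi$ on $(-3L^2,3L^2)^{\mathcal E}$ *admissible* if, for each non-loop $e$, $\partial_e\Phi=0$ wherever $g_e<t-1/L$. Derivatives of admissible functions are admissible.

On this domain $|t\rho_k\rho_l-t|<1/(4L)$. Write $\mathbf 1[G^-=H]$ as a product of step functions of $g_{kl}-t\rho_k\rho_l$, and smooth each step at a scale tending to zero. This shows that $\mathbf 1[G^-=H]$ is, almost surely on $\mathcal A_2$, a bounded limit of admissible functions of $g$.

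### 4.2 Integration by Parts

For a tensor-valued function $\phi$ of $X$, define
$$|\phi|_j=\max_{0\le i\le j}L^{-5i}|\nabla^i\phi|,\qquad \|\phi\|_{(j)}=(\mathbb E|\phi|_j^2)^{1/2}.$$
For $\alpha\in\mathcal E^r$, write $\partial_\alpha=\partial_{\alpha_1}\cdots\partial_{\alpha_r}$.

**Lemma 4.2.** *Let $1\le r\le R$, and let $\phi=(\phi_\alpha)_{\alpha\in\mathcal E^r}$ be smooth and supported in the support of $\chi$. There is a function $W(\phi)$ of $X$, linear in $\phi$, such that:*

1. *$\sum_\alpha\mathbb E[\phi_\alpha\,\partial_\alpha\Phi(g)]=\mathbb E[W(\phi)\Phi(g)]$ for every admissible $\Phi$.*
2. *$\mathbb E\,W(\phi)^2\le L^{12r}\,\mathbb E\sum_{\alpha\text{ active}}|\phi_\alpha|_r^2$.*
3. *If $\phi_\alpha$ is the only nonzero component, then $W(\phi)=0$ unless $\mathcal A_2$ holds and $\alpha$ is active.*

*Proof.* **Step 1: Moving the active inner products.** Let $J$ be the Jacobian of $X\mapsto g$. For $\lambda\in\mathbb R^{\mathcal E}$,
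$$(J^\top\lambda)_k=d^{-1/2}\sum_{l=1}^n\lambda_{kl}x_l\qquad(k\ge3).$$
Suppose $\mathcal A_2$ holds and $\lambda$ is supported on active pairs. Each sum has at most $s$ nonzero terms, and each pair occurs in one or two sums. So (G3) gives
$$\tfrac12|\lambda|^2\le|J^\top\lambda|^2\le3|\lambda|^2.\tag{8}$$

Let $\Omega$ be the diagonal matrix with entry $\omega(g_e)$ on non-loops and $1$ on loops. Define
$$M=\Omega JJ^\top\Omega+\mathrm{Id}-\Omega^2,\qquad F=J^\top\Omega M^{-1}\Omega .$$
By (8), $M\succeq\frac12\mathrm{Id}$ on $\mathcal A_2$. Since $\Omega JF=\Omega-(\mathrm{Id}-\Omega^2)M^{-1}\Omega$, every $\lambda\in\mathbb R^{\mathcal E}$ satisfies
$$(JF\lambda)_e=\lambda_e\quad\text{whenever }\Omega_{ee}=1 .$$
If $\Psi$ is admissible, then $\partial_e\Psi\ne0$ forces $\Omega_{ee}=1$. The chain rule therefore gives
$$\langle F\lambda,\nabla(\Psi\circ g)\rangle=\sum_e\lambda_e\,\partial_e\Psi(g).\tag{9}$$

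**Step 2: Derivatives of $F$.** For an operator-valued function $A(X):\mathcal H\to\mathcal H'$, regard $\nabla^jA$ as an operator from $\mathcal H$ to $(\mathbb R^{(n-2)d})^{\otimes j}\otimes\mathcal H'$. Call $A$ *$(\gamma,b)$-regular* at a point if $\|\nabla^jA\|\le\gamma b^j$ there for $0\le j\le R$.

Tensoring with an identity preserves regularity. By Leibniz's rule, a product of a $(\gamma,b)$-regular and a $(\gamma',b')$-regular operator is $(\gamma\gamma',b+b')$-regular. The same rule gives, for $b=O(L^3)$ and $j\le R$,
$$|A\psi|_j\le\gamma(1+b/L^5)^j|\psi|_j\le2\gamma|\psi|_j.\tag{10}$$

Fix a point of $\mathcal A_2$, and let $\Pi$ be the constant projection onto the pairs active at that point. Nearby, $\Omega=\Pi\Omega=\Omega\Pi$. We check three operators.

- **$\Omega$ is $(1,CL^3)$-regular.** Each $g_e$ has degree at most two, with $|\nabla g_e|,|\nabla^2g_e|\le2$. The chain rule for $\nabla^j\omega(g_e)$ has at most $j^j$ terms, each of norm at most $(CL^2)^j$. Since $\Omega$ is diagonal, $\|\nabla^j\Omega\|$ is the largest of these tensor norms.
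- **$J^\top\Pi$ is $(2,1)$-regular.** It is affine in $X$ and has norm at most $\sqrt3$. The derivative of $(J^\top\lambda)_k$ in $x_l$ is $\lambda_{kl}\mathrm{Id}_d/\sqrt d$, so $|\nabla(J^\top\Pi)\lambda|^2\le2|\lambda|^2$.
- **$\Pi J$ is $(2,1)$-regular.** It is affine with the same norm. Each vertex lies in at most $s$ active pairs, so $|\nabla(\Pi J)v|^2\le(s/d)|v|^2$.

Hence $M$ and $J^\top\Omega$ are $(C,CL^3)$-regular. For $\psi'=M^{-1}\psi$, differentiate $M\psi'=\psi$ and use $\|M^{-1}\|\le2$ to get
$$|\psi'|_j\le2|\psi|_j+C\big((1+C/L^2)^j-1\big)|\psi'|_j .$$
The last coefficient is $o(1)$ for $j\le R$, so $|\psi'|_j\le4|\psi|_j$. Together with (10),
$$|F\psi|_j\le C|\psi|_j\quad\text{on }\mathcal A_2.\tag{11}$$
This also holds when $F$ acts on one index of a tensor.

**Step 3: Iteration.** By (4), $\nabla^i\delta v$ equals $\delta\nabla^iv$ plus $i$ reindexed copies of $\nabla^{i-1}v$. Applying the inequality in (4) componentwise gives
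$$\|\delta v\|_{(j-1)}\le3\sqrt j\,L^5\|v\|_{(j)}\qquad(1\le j\le R).\tag{12}$$

Set $\psi_r=\Omega^{\otimes r}\phi$ and $\psi_{j-1}=\delta(F\psi_j)$, where $F$ and $\delta$ act on the first index. Let $W(\phi)=\psi_0$.

Admissibility gives $\sum_\alpha\phi_\alpha\partial_\alpha\Phi=\sum_\alpha(\psi_r)_\alpha\partial_\alpha\Phi$. By (9) and (4), each passage from $\psi_j$ to $\psi_{j-1}$ removes one derivative from $\Phi$ and preserves the expectation. This proves part 1.

By (10), $|\psi_r|_r^2\le4^r\sum_{\alpha\text{ active}}|\phi_\alpha|_r^2$. By (11) and (12), $\|\psi_{j-1}\|_{(j-1)}\le\frac12L^6\|\psi_j\|_{(j)}$. This proves part 2.

Part 3 holds because $\delta F$ does not enlarge supports. ∎

### 4.3 The Walk Expansion

Write $P_a(H)=\mathbb P_a[G^-=H]$ and $Q_a(H)=\mathbb E_a[\chi\,\mathbf 1[G^-=H]]$.

**Lemma 4.3.** *There are functions $S_0,S_3,\dots,S_{R+1}$ of $(a,X)$ whose sum $S$ satisfies*
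$$Q_a(H)-Q_0(H)=\int_0^a\mathbb E_b\big[S\,\mathbf 1[G^-=H]\big]\,\mathrm db\tag{13}$$
*for all $H$ and $a\in I$. Uniformly in $a\in I$, we have $\mathbb E_a|S_0|\le n^{-20}$ and, for $\ell\ge3$,*
$$\mathbb E_a|S_\ell|\le L^{C\ell}\frac{p\Delta^{\ell-2}}{d^{(\ell-3)/2}},\qquad \mathbb E_aS_\ell^2\le L^{C\ell}\frac{p\Delta^{\ell-2}}{d^{\ell-3}}.\tag{14}$$

*Proof.* **Step 1: The recursion.** Let $z=d^{-1/2}\,\mathrm dx_1/\mathrm da$. Then $\langle z,x_1\rangle=0$, $\langle z,x_2\rangle=\sqrt d$ and $|z|\le2$. For $k\ge3$, put $u_k=\langle z,x_k\rangle$ and $D_k=\langle z,\nabla_{x_k}\rangle$. We have
$$\frac{\mathrm dg_{1k}}{\mathrm da}=u_k,\qquad D_kg_{k1}=0,\qquad D_kg_{k2}=1,\qquad D_kg_{kl}=\frac{u_l}{\sqrt d}\quad(l\ge3).$$
The last identity includes $l=k$. So Gaussian integration by parts gives, for smooth $\Psi$,
$$\mathbb E[\chi u_k\Psi]=\mathbb E[\chi\,\partial_{k2}\Psi]+\mathbb E[(D_k\chi)\Psi]+d^{-1/2}\sum_{l\ge3}\mathbb E[\chi u_l\,\partial_{kl}\Psi].$$

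For $\mathbf k\in\{3,\dots,n\}^r$, write $\partial_{\mathbf k}=\partial_{1k_1}\partial_{k_1k_2}\cdots\partial_{k_{r-1}k_r}$. Let $\sum^{(r)}$ denote summation over all such $\mathbf k$. Differentiating in $a$ and applying the recursion $R-1$ times yields
$$\begin{aligned}\frac{\mathrm d}{\mathrm da}\mathbb E[\chi\Phi]={}&\sum_{r=1}^{R-1}d^{-\frac{r-1}2}\sum\nolimits^{(r)}\mathbb E[\chi\,\partial_{\mathbf k}\partial_{k_r2}\Phi]&&\text{(main terms)}\\&+\mathbb E\Big[\frac{\mathrm d\chi}{\mathrm da}\Phi\Big]+\sum_{r=1}^{R-1}d^{-\frac{r-1}2}\sum\nolimits^{(r)}\mathbb E[(D_{k_r}\chi)\,\partial_{\mathbf k}\Phi]&&\text{(cutoff terms)}\\&+d^{-\frac{R-1}2}\sum\nolimits^{(R)}\mathbb E[\chi u_{k_R}\,\partial_{\mathbf k}\Phi].&&\text{(remainder)}\end{aligned}$$

Distinct sequences $\mathbf k$ give distinct ordered tuples of pairs. For admissible $\Phi$, Lemma 4.2 rewrites each sum as the expectation of $\Phi$ times a weight that does not depend on $\Phi$. These weights are continuous in $(a,X)$ and compactly supported.

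Let $S_{r+2}$ be the weight of the $r$-th main term, and let $S_0$ collect all other terms. Integrate in $a$ and let $\Phi$ tend to $\mathbf 1[G^-=H]$. Dominated convergence gives (13).

**Step 2: Counting active walks.** Let $\pi_{\mathbf k}$ be the probability that $\mathcal A_2$ holds and the walk $1,k_1,\dots,k_r,2$ is active. We claim that
$$\sum\nolimits^{(r)}\pi_{\mathbf k}\le Cps^r.\tag{15}$$

These events are rotation invariant. So we may take $x_2=ax_1+\sqrt{d(1-a^2)}\,y$, where $y$ is an independent uniform unit vector orthogonal to $x_1$. Condition on all vectors except $x_2$. We may assume that the pairs avoiding vertex $2$ satisfy (G1) and (G2) with $j=2$, since otherwise $\mathcal A_2$ fails.

At most $s^r$ sequences then have their first $r$ pairs active. For each of them,
$$g_{k_r2}=ag_{1k_r}+\sqrt{1-a^2}\,\langle y,x_{k_r}\rangle .$$
The first term is at most $1/L$ in absolute value. The second has the form $\rho Y$ of Lemma 2.1A. So the last pair is active with probability at most $Cp$, which proves (15).

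**Step 3: The main terms.** We have $|\chi|_R=1$ on $\mathcal A_1$, $|\chi|_R=0$ off $\mathcal A_2$, and $|\chi|_R\le e^{CL^2}$ everywhere. By (7), each walk contributes at most $\pi_{\mathbf k}+e^{-L^3/2}$ to the expectation in part 2 of Lemma 4.2. Therefore
$$\mathbb ES_{r+2}^2\le d^{-(r-1)}L^{12(r+1)}\sum\nolimits^{(r)}\big(\pi_{\mathbf k}+e^{-L^3/2}\big).$$

By linearity, $S_{r+2}$ is also the sum of the weights of the individual walks. By part 3 of Lemma 4.2, the weight of $\mathbf k$ is supported on an event of probability $\pi_{\mathbf k}$. Applying Cauchy–Schwarz to each weight gives
$$\mathbb E|S_{r+2}|\le d^{-(r-1)/2}L^{6(r+1)}\sum\nolimits^{(r)}\big(\pi_{\mathbf k}+e^{-L^3/2}\big).$$
There are at most $e^{CL^2}$ walks, so (15) gives (14).

**Step 4: The other terms.** The coefficients of the cutoff terms vanish near $\mathcal A_1$. By (7) and Lemma 4.2, their total weight has $L^2$ norm at most $e^{CL^2-L^3/2}$.

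In the remainder, $|\chi u_k|_R\le C\sqrt d$ on $\mathcal A_1$, and at most $s^R$ tuples are active there. Its weight therefore has $L^2$ norm at most
$$Cd\,(L^{12}s/d)^{R/2}+e^{CL^2-L^3/2}\le n^4L^{-L}.$$
Both bounds are $o(n^{-20})$. ∎

### 4.4 Proof of Proposition 4.1

Let $P(H)=\mathbb P[G^-=H]=\int P_a(H)\,\mathrm d\mathcal D(a)$. Suppressing the argument $H$, define
$$\mathrm{osc}=\int_I\mathbb E_b\big[|S|\,\mathbf 1[G^-=H]\big]\,\mathrm db,$$
$$\mathrm{err}=\int_I(P_a-Q_a)\,\mathrm d\mathcal D+\int_{I^c}(P_a+Q_0)\,\mathrm d\mathcal D+\frac1{|I|}\int_I(P_b-Q_b)\,\mathrm db .$$
By (7) and $\mathcal D(I^c)\le2e^{-L^2/2}$, we have $\sum_H\mathrm{err}(H)\le n^{-20}$.

Fix $H$ with $P>0$, and put $Z=(2\,\mathrm{osc}+\mathrm{err})/P$. By (13), $|Q_a-Q_0|\le\mathrm{osc}$ on $I$. The function $\mathbf 1[a\ge\tau]-p$ has mean zero and mean absolute value at most $2p$ under $\mathcal D$. Hence
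$$|q-p|=\frac1P\Big|\int(\mathbf 1[a\ge\tau]-p)(P_a-Q_0)\,\mathrm d\mathcal D\Big|\le pZ+\frac{\mathrm{err}}P.\tag{16}$$
Comparing both $P$ and $P_b$ with $Q_0$ also gives
$$\frac1{|I|}\int_IP_b\,\mathrm db\le P+2\,\mathrm{osc}+\mathrm{err}=P(1+Z).\tag{17}$$

Let $S'=\sum_{\ell\in\mathcal L_2}S_\ell$, and set
$$Z_1=\frac1P\int_I\mathbb E_b\big[|S-S'|\,\mathbf 1[G^-=H]\big]\mathrm db,\qquad Z_2=\frac{|I|}P\int_I\mathbb E_b\big[S'^2\,\mathbf 1[G^-=H]\big]\mathrm db .$$
Cauchy–Schwarz and (17) give $\mathrm{osc}/P\le Z_1+\sqrt{Z_2(1+Z)}$. Using $2\sqrt{Z_2Z}\le2Z_2+Z/2$ and rearranging,
$$Z\le4Z_1+4Z_2+4\sqrt{Z_2}+2\,\mathrm{err}/P .$$
By (16), we may take
$$\xi=4p(Z_1+Z_2)+2\,\mathrm{err}/P,\qquad \zeta=4p\sqrt{Z_2}.$$

It remains to average over $H\sim P$. Put $y=p\Delta^{\ell-2}$, so that $n^2py=\Delta^\ell$ and $\min(y,\sqrt y)\le2y/w_\ell$. Since $|I|=2L/\sqrt d$, the two bounds in (14) give
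$$n^2p\,|I|\,\mathbb E_b|S_\ell|\le L^{C\ell}\frac{\mu_\ell}{w_\ell},\qquad n\sqrt p\,|I|\,(\mathbb E_bS_\ell^2)^{1/2}\le L^{C\ell}\frac{\mu_\ell}{\sigma_\ell}.$$
Sum the first over $\mathcal L_1$, adding the contribution of $S_0$, to bound $n^2p\,\mathbb EZ_1$. Sum the second over $\mathcal L_2$ to bound $(n^2p\,\mathbb EZ_2)^{1/2}$. Enlarging $C$ absorbs the numerical factors. ∎

### 4.5 Deriving Theorem 1.1 from Proposition 4.1

*Proof of Theorem 1.1.* Order the pairs, and let $q_e=\mathbb P[G_e=1\mid G_{<e}]$. By symmetry, Proposition 4.1 applies to every pair. Taking conditional expectations gives $|q_e-p|\le\xi_e+\zeta_e$, where $\xi_e,\zeta_e$ are functions of $G_{<e}$ with the same moment bounds.

Let $q'_e$ be the point of $[p-\zeta_e,p+\zeta_e]$ closest to $q_e$. It lies between $p$ and $q_e$, and $|q_e-q'_e|\le\xi_e$. With independent uniform $\theta_e\in[0,1]$, generate sequentially
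$$G_e=\mathbf 1[\theta_e\le q_e],\qquad G'_e=\mathbf 1[\theta_e\le q'_e].$$
Then $G$ has the geometric law and $\mathbb E\operatorname{dist}(G,G')\le\Sigma_1+\Sigma_2^2+n^{-10}$.

Moreover, $\mathbb P[G'_e=1\mid G'_{<e}]=\mathbb E[q'_e\mid G'_{<e}]$. The chain rule, (5) and Jensen's inequality give
$$\mathrm{KL}(G'\|\mathsf G(n,p))\le\sum_e2\,\mathbb E\zeta_e^2/p\le\Sigma_2^2 .$$
By Pinsker's inequality, we can extend the coupling to $H\sim\mathsf G(n,p)$ with $\mathbb P[H\ne G']\le\Sigma_2$. Markov's inequality gives
$$\mathbb P[\operatorname{dist}(G,H)>m]\le\frac{\Sigma_1+\Sigma_2^2+n^{-10}}{\max(m,1)}+\Sigma_2 .$$

Put $\ell$ in $\mathcal L_1$ exactly when $mw_\ell\ge\sigma_\ell$. By (1) and $\ell\le3(\ell-2)$,
$$\frac{\Sigma_1}{\max(m,1)}+\Sigma_2\le2\sum_{\ell\ge3}\Big(\frac{L^{6C}d_\star}d\Big)^{(\ell-2)/2}.$$
This is $o(1)$ when $d\ggg d_\star$. ∎

*Proof of Corollary 1.2.* For part 1, take $d'=d/L^C\ge\Delta$ and $m=n^2p^{3/2}\sqrt{\Delta/d'}$. Since $w_\ell\ge\sqrt{p\Delta^{\ell-2}}$, we have $d_\ell^{\,\ell-2}\le\Delta^{\ell-3}d'$. Hence $d_\star\le d'$.

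For part 2, take $m=\Delta^{1+1/\delta}$. If $\ell-2\ge2/\delta$, then $d_\ell\le\Delta^{\ell/(\ell-2)}\le\Delta^{1+\delta}$. Otherwise $\Delta^\ell/m\le\Delta^{(1+\delta)(\ell-2)/2}$, and again $d_\ell\le\Delta^{1+\delta}$. ∎

The test will use one more consequence of Proposition 4.1.

**Corollary 4.4.** *If $\Delta\lll d\le n^4$, then $\mathrm{KL}(\mathsf{RGG}(n,\mathbb S^{d-1},p)\|\mathsf G(n,p))\le L^C\Delta^3/d$.*

*Proof.* Take $\mathcal L_1=\emptyset$. Then $\Sigma_2$ is a geometric sum bounded by $L^C\sqrt{\Delta^3/d}$. Since $|q_e-p|\le2\max(\xi_e,\zeta_e)$, the chain rule and (5) bound the relative entropy by
$$\sum_e\mathbb E[4L\xi_e+8\zeta_e^2/p]\le CL(\Sigma_2^2+n^{-10}).$$
Finally, $\Delta^3/d\ge n^{-4}$. ∎

## 5 Robust Testing

Part 1 of Theorem 1.3 follows from Theorem 1.1. Given an Erdős–Rényi sample, the adversary draws its partner from the coupling and substitutes it whenever the budget allows. Geometric samples are left alone. The two resulting laws are at total variation distance $o(1)$. By averaging, for each test some deterministic adversary does at least as well.

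We turn to part 2. Until the last paragraph of Section 5.4, assume
$$L^{C_1}\Delta\le d\le d_\star/L^{C_2},\tag{18}$$
where first $C_1$ and then $C_2$ are chosen large. Constants written $C$ do not depend on them. Since $d_\star\le\Delta^3$, (18) implies $\Delta\ge L^{C_1/2}$ and $d\le n^3$.

### 5.1 The Clipped Cycle Statistic

Fix $3\le\ell\le L$. Take disjoint vertex sets $U_1,\dots,U_\ell$ of size $N=\lfloor n/\ell\rfloor$, and put $\Lambda=Np$. Then
$$1\le\Delta/(2L)\le\Lambda\le\Delta,\qquad N\vartheta\le\sqrt\Lambda,\qquad\vartheta\le p .$$

**Algorithm 1.** On input $H$:

1. Form the blocks $A_j=(H_{uv}-p)_{u\in U_j,v\in U_{j+1}}$, where $U_{\ell+1}=U_1$.
2. For $j<\ell$, obtain $\bar A_j$ by capping the singular values of $A_j$ at $L^2\sqrt\Lambda$.
3. Obtain $B(H)$ by clipping the entries of $\bar A_1\cdots\bar A_{\ell-1}$ to $[-b,b]$, where $b=L^{4\ell}w_\ell$.
4. Report "geometric" if
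$$T(H):=\sum_{u\in U_1,\,v\in U_\ell}(H_{uv}-p)B(H)_{uv}\ \ge\ T_\star:=\frac d4\Big(\frac{c_0\Lambda}{\sqrt d}\Big)^\ell .$$

The algorithm runs in polynomial time, and $T_\star\ge L^{-C\ell}\mu_\ell$.

### 5.2 Analysis of the Corruptions

**Lemma 5.1.** *Under either model, with probability $1-o(1)$, every $H$ with $\operatorname{dist}(G,H)\le m$ satisfies*
$$|T(H)-T(G)|\le L^{C\ell}\,(m+1+\Delta^3/d)\,w_\ell .$$

*Proof.* Let $\kappa$ be the bound of Corollary 4.4, and put $m'=\lceil m+L(\kappa+1)\rceil$. First take $G\sim\mathsf G(n,p)$ and condition on $A_1,\dots,A_{\ell-1}$.

Fix at most $m'$ edits in these blocks, and let $\Gamma$ be the resulting change in $B$. Capping singular values and clipping entries are Euclidean projections onto convex sets. Both are therefore $1$-Lipschitz in Frobenius norm. Telescoping the product gives
$$|\Gamma|\le\ell(L^2\sqrt\Lambda)^{\ell-2}\sqrt{m'},\qquad\max_{u,v}|\Gamma_{uv}|\le2b .$$
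The last block is independent of $\Gamma$. By (2) with $x=4m'L$,
$$\Big|\sum_{u,v}(G_{uv}-p)\Gamma_{uv}\Big|\le\sqrt{2px}\,|\Gamma|+2bx\le L^{C\ell}m'w_\ell$$
except with probability $2n^{-4m'}$.

There are at most $n^{2m'}$ choices of edits. Edits in the last block change $T$ by at most a further $m'b$. So the conclusion fails under $\mathsf G(n,p)$ with probability at most $e^{-m'}$. By (6), it fails under the geometric model with probability at most $(\kappa+1)/m'\le1/L$. ∎

### 5.3 Analysis of the Uncorrupted Graphs

Under $\mathsf G(n,p)$, $T$ has mean zero and variance at most $p\,\mathbb E|B|^2\le pN(L^4\Lambda)^{\ell-1}$. So with high probability
$$|T(G)|\le L^{C\ell}\sigma_\ell.\tag{19}$$

**Lemma 5.2.** *Under the geometric model, $T(G)\ge2T_\star-L^{C\ell}\sigma_\ell$ with probability $1-o(1)$.*

*Proof.* Let $T_0=\operatorname{tr}(A_1\cdots A_\ell)$. Lemma 2.1B gives $\mathbb ET_0=N^\ell\operatorname{tr}K^\ell\ge2T_\star$. We show that $T=T_0$ with high probability and that $\operatorname{Var}T_0\le C^\ell\Lambda^\ell$. Chebyshev's inequality then finishes the proof.

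**Step 1: No singular value is capped.** Apply (3) to the functions $K(V_u,\cdot)$ for $u\in U_j$. Each has squared norm at most $p$. So their Gram matrix has expected norm at most $2N\vartheta^2+CpL\le CpL$.

Given the vectors in $U_j$, the columns of $A_j$ are independent and have this Gram matrix as their second moment. Binomial tails bound their expected maximal squared norm by $C(\Lambda+L)$. A second application of (3) gives $\mathbb E\|A_j\|^2\le CL^2\Lambda$. Thus some block is capped with probability $O(\ell/L^2)=o(1)$.

**Step 2: No entry is clipped.** Define the signed path counts
$$\mathcal P_1=K,\qquad\mathcal P_j(x,y)=\sum_{u\in U_j}\mathcal P_{j-1}(x,V_u)K(V_u,y)\quad(2\le j<\ell).$$
Then $(A_1\cdots A_{\ell-1})_{uv}=\mathcal P_{\ell-1}(V_u,V_v)$, and always $|\mathcal P_j|\le e^{L^2}$. Put $v_j=p\Lambda^{j-1}$ and $b_j=L^{4j}(1+\sqrt{v_j})$.

From now on, $x,y$ are fresh independent uniform points. We claim that, except with probability $\varepsilon_j=n^{2j}e^{-L^3}$,
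$$\|\mathcal P_j(x,\cdot)\|_2\le L^{4j}\sqrt{v_j}\qquad\text{and}\qquad|\mathcal P_j(x,y)|\le b_j.\tag{20}$$

This is clear for $j=1$. For the induction step, let $f=\mathcal P_{j-1}(x,\cdot)$ and $\tilde f=f\,\mathbf 1[|f|\le b_{j-1}]$. Except with probability $(N+1)\varepsilon_{j-1}$, the bound on $\|f\|_2$ holds and $f(V_u)=\tilde f(V_u)$ for all $u\in U_j$.

Apply Lemma 2.1C to $\tilde f$ and $\tilde f^2$, using $K(\cdot,y)^2=(1-2p)K(\cdot,y)+p(1-p)$. Except with probability $2e^{-L^3}$ over $y$,
$$|K\tilde f(y)|\le\vartheta\|f\|_2+e^{-L^3},\qquad\int\tilde f^2K(\cdot,y)^2\le2p\|f\|_2^2+e^{-L^3}.\tag{21}$$

Now condition on $f$ and $y$. Apply (2) at level $L^3$ to the centered versions of the scalars $\tilde f(V_u)K(V_u,y)$ and of the functions $\tilde f(V_u)K(V_u,\cdot)$. These functions have norm at most $\sqrt p\,b_{j-1}$, second moment at most $p\|f\|_2^2$, and mean of norm at most $\vartheta\|f\|_2$. Using $N\vartheta\le\sqrt\Lambda$, we obtain
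$$|\mathcal P_j(x,y)|\le CL^3(\sqrt\Lambda\|f\|_2+b_{j-1}),\qquad\|\mathcal P_j(x,\cdot)\|_2\le CL^3(\sqrt\Lambda\|f\|_2+\sqrt p\,b_{j-1}).$$
These imply (20). The total failure probability is at most $(N+1)\varepsilon_{j-1}+6e^{-L^3}\le\varepsilon_j$.

Since $b_{\ell-1}\le b$, a union bound over the entries shows that $T=T_0$ with high probability.

**Step 3: Second moments of paths.** With $f$ as above,
$$\mathbb E[\mathcal P_j(x,y)^2\mid f,x,y]\le N\int f^2K(\cdot,y)^2+N^2(Kf(y))^2 .$$
The average of the right side over $y$ is at most $2\Lambda\|f\|_2^2$. By induction, $\mathbb E\mathcal P_j(x,y)^2\le2^jv_j$.

The bounds (21) also hold with $f$ in place of $\tilde f$. So the right side is at most $4\Lambda\|f\|_2^2+e^{-L^3/2}$, except with probability $2e^{-L^3}$. Multiplying by $K(x,y)^2$ and averaging gives
$$\mathbb E[K(x,y)^2\mathcal P_j(x,y)^2]\le C2^jpv_j\qquad(j\ge2).\tag{22}$$

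Next, iterate Lemma 2.1C starting from $\|K(x,\cdot)\|_1\le2p$. For $2\le h<\ell$, this gives $|K^h(x,y)|\le4p\vartheta^{h-1}$ except with probability $e^{-L^3}$. Hence
$$\mathbb E[K^h(x,y)^2\mathcal P_j(x,y)^2]\le C2^jp^2\vartheta^{2h-2}v_j\qquad(h\ge2).\tag{23}$$
In (22) and (23), the exceptional events contribute at most $e^{CL^2-L^3}$. This is negligible, since the right sides are at least $e^{-CL^2}$.

**Step 4: The variance.** For $1\le h<\ell$, let
$$\Theta_h=\sum_{u_h\in U_h,\dots,u_{\ell-1}\in U_{\ell-1}}K^h(y,V_{u_h})K(V_{u_h},V_{u_{h+1}})\cdots K(V_{u_{\ell-1}},y).$$
Let $\Theta_\ell=K^\ell(y,y)$, which is a constant. The terms of $T_0$ through any one vertex sum to a copy of $\Theta_1$. So the Efron–Stein inequality gives $\operatorname{Var}T_0\le\ell N\operatorname{Var}\Theta_1$.

Given everything outside $U_h$, the variable $\Theta_h$ is a sum of $N$ independent terms with total mean $N\Theta_{h+1}$. Unconditionally, each term has the law of $K^h(x,y)\mathcal P_{\ell-h}(x,y)$. Thus
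$$\operatorname{Var}\Theta_h\le N\,\mathbb E[K^h(x,y)^2\mathcal P_{\ell-h}(x,y)^2]+N^2\operatorname{Var}\Theta_{h+1}.$$
Iterating,
$$\operatorname{Var}T_0\le\ell\sum_{h=1}^{\ell-1}N^{2h}\,\mathbb E[K^h(x,y)^2\mathcal P_{\ell-h}(x,y)^2].$$
By (22), (23) and $N\vartheta\le\sqrt\Lambda$, each summand is at most $C2^\ell\Lambda^\ell$. ∎

### 5.4 Putting It All Together

By Lemma 5.1, (19) and Lemma 5.2, there is an absolute constant $C_0$ such that Algorithm 1 succeeds whenever
$$\mu_\ell\ge L^{C_0\ell}\big(\sigma_\ell+(m+1+\Delta^3/d)\,w_\ell\big).\tag{24}$$
We choose $\ell$ in two cases.

**Case 1: $\Delta^3/d\ge(m+1)L^{C_1}$.** Take $\ell=3$. Then $\mu_3/\sigma_3=\sqrt{\Delta^3/d}\ge L^{C_1/2}$. Also $w_3\le2\sqrt\Delta$, so
$$(m+1+\Delta^3/d)\,w_3\le4\mu_3\sqrt{\Delta/d}\le4L^{-C_1/2}\mu_3 .$$
Thus (24) holds for large $C_1$.

**Case 2: $\Delta^3/d<(m+1)L^{C_1}$.** Choose $\ell$ with $d_\ell\ge d_\star/2$. By (18), $\Delta^{\ell/(\ell-2)}\ge d_\ell\ge L\Delta$, which forces $\ell\le L$. Since $w_\ell\le2\sigma_\ell$, the bracket in (24) is at most $5L^{C_1}(\sigma_\ell+mw_\ell)$. By (1),
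$$\mu_\ell\ge(L^{C_2}/2)^{\ell/6}(\sigma_\ell+mw_\ell).$$
Thus (24) holds for large $C_2$.

**Smaller dimensions.** It remains to remove the lower bound in (18). Assume $L^2\le d\le d_\star/L^{C_3}$, with $C_3$ large in terms of $C_1$ and $C_2$. Then $\Delta\ge L^{C_3/3}$.

If $d\le\Delta/L$, we apply [BB25, Theorem 1.3]. For an absolute $c>0$, it gives a polynomial-time test against $c\binom n2p$ corruptions whenever $d=\omega(\log(1/p))$ and $d\le c\log(1/p)\min(\Delta,\Delta^2/L^2)$. These conditions hold here, and we take $\epsilon_0=c/3$.

If $\Delta/L<d<L^{C_1}\Delta$, we keep only $n'=\lfloor n/L^{C_1+1}\rfloor$ vertices and leave the budget at $m$. Then $1\le n'p\le d/L^{C_1}$. Definition 2 gives $d_\star(n',p,m)\ge(n'/n)^6d_\star(n,p,m)$. So (18) holds for the induced subgraph once $C_3$ is large, and Algorithm 1 applies to it. This completes the proof of Theorem 1.3. ∎

## 6 Discussion and Open Problems

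### 6.1 Efficient Adversaries

Our coupling uses exact conditional edge probabilities, and we do not know how to compute them efficiently.

**Problem 2.** Can the coupling of Theorem 1.1 be implemented in polynomial time, starting from either graph?

A positive answer would also give the reverse coupling requested in [BB25].

### 6.2 Removing the Logarithms

As $d$ crosses a polylogarithmic window around $\Delta$, the fraction of edges that must be changed falls from a constant to at most $\sqrt p$.

**Problem 3.** For $p\to0$, does this drop occur at a sharp constant multiple of $np\log(1/p)$? What are the exact logarithmic factors in the other phases?

## Appendix A: Proof of Lemma 2.1

**Part A.** Represent uniform points as normalized Gaussians. Each of $\rho Y$ and $\sqrt d\langle V_1,V_2\rangle$ can then be coupled within $1/L$ of a standard Gaussian $Z$, except with probability $e^{-L^2/3}=o(p)$. Hence
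$$\mathbb P[\rho Y\ge t-3/L]\le\mathbb P[Z\ge t-4/L]+o(p),\qquad\mathbb P[Z\ge t+1/L]\le p+o(p).$$
The Gaussian hazard rate is at most $L$ on $[t-4/L,t+1/L]$. So the two Gaussian tails differ by a factor of at most $e^5$.

**Part B.** The operator $K$ annihilates constants. By the Funk–Hecke formula, it acts on spherical harmonics of degree $j\ge1$ with eigenvalue
$$\lambda_j=\mathbb E_{a\sim\mathcal D}\big[\mathbf 1[a\ge\tau]\,\mathsf q_j(a)\big],\qquad\mathsf q_j(a)=\mathbb E\big(a+\mathrm i\sqrt{1-a^2}\,y\big)^j .$$
Here $y$ is a coordinate of a uniform point of $\mathbb S^{d-2}$, and the second formula is Laplace's integral for the normalized Gegenbauer polynomial. The multiplicity $\nu_j$ satisfies $\binom{d+j-2}j\le\nu_j\le d^j$.

Since $\tau\ge0$, we have $\lambda_1\ge p\,\mathbb E[a\mid a\ge0]\ge c_0p/\sqrt d$.

For $j\le L$ and $|a|\le L^2/\sqrt d$, Minkowski's inequality gives $|\mathsf q_j(a)|\le(2L^2/\sqrt d)^j$. Larger $a$ contribute at most $e^{-L^4/2}$ to $\lambda_j$, because $|\mathsf q_j|\le1$. Thus $|\lambda_j|\le2p(2L^2/\sqrt d)^j$.

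For $j>L$ we have $\nu_j\ge n^{100}$. Since $\sum_j\nu_j\lambda_j^2=p(1-p)$, this gives $|\lambda_j|\le n^{-50}$.

It follows that $\|K\|=\lambda_1\le\vartheta$ and
$$\sum_{j\ge2}\nu_j|\lambda_j|^3\le8p^3\sum_{j\ge2}(8L^6/\sqrt d)^j+n^{-50}=o(d\lambda_1^3).$$
Therefore $\operatorname{tr}K^\ell\ge d\lambda_1^\ell-\lambda_1^{\ell-3}\sum_{j\ge2}\nu_j|\lambda_j|^3\ge d\lambda_1^\ell/2$.

**Part C.** We follow the transport idea of [LMSY22]. By splitting $f$ into its positive and negative parts, it suffices to treat $f\ge0$ with both occurrences of $e^{-L^3}$ halved. The claim is trivial if $\|f\|_1\le e^{-L^3}/2$. Otherwise $\pi=f/\|f\|_1$ is a probability density bounded by $2e^{2L^3}$.

Let $r=CL^{3/2}/\sqrt d$. By concentration on the sphere, the $r$-neighborhood $A^r$ of a set $A$ of measure at least $e^{-4L^3}$ has measure at least $1-e^{-L^3}$. Smaller sets have $\pi$-measure at most $e^{-L^3}$. So $\pi(A)\le\mathsf{Unif}(A^r)+e^{-L^3}$ for all closed $A$. Strassen's theorem [Str65] then couples $u\sim\pi$ with a uniform $u_0$ so that $|u-u_0|\le r$, except with probability $e^{-L^3}$.

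Suppose that one of the sets $\{K\pi>\vartheta\}$ and $\{K\pi<-\vartheta\}$ has measure at least $e^{-L^3}/4$. Draw $y$ uniformly from that set, independently of $(u,u_0)$. Its density is at most $4e^{L^3}$. So, except with probability $2e^{-L^3}$,
$$|\langle u-u_0,y\rangle|\le h:=rL^2/\sqrt d .$$

Also $\langle u_0,y\rangle\sim\mathcal D$. By [BB25, Lemma 2.1D], $\mathcal D([\tau-h,\tau+h])\le Chp\sqrt{dL}$ whenever $h\le c/\sqrt{dL}$, which holds here. Therefore
$$\big|\mathbb E\,K\pi(y)\big|=\big|\mathbb P[\langle u,y\rangle\ge\tau]-p\big|\le CpL^4/\sqrt d+2e^{-L^3}<\vartheta .$$
This contradicts the choice of the set. ∎
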